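\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref,mdframed}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Vs}{\mathsf{V}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\Cs}{\mathsf{C}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\emm}{\mathrm{e}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\let\epsilon=\varepsilon

\title{Sampling spin glasses on arbitrary graphs\\ up to the Kesten--Stigum threshold}
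\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On graphs whose self-avoiding walks grow at rate $d$, general sampling algorithms for the Ising model stop at the uniqueness threshold $d\tanh\beta=1$, beyond which the problem is hard in the worst case. Random instances are expected to remain tractable up to the much larger Kesten--Stigum threshold $d\tanh^2\beta=1$. Algorithms that reach this threshold have relied on a special geometry, namely a complete graph or a locally tree-like random graph.

We show that random signs on the edges suffice, whatever the graph. For every graph of maximum degree $d+1$ and every external field, the $\pm\beta$ spin glass admits, with high probability over the signs, a polynomial-time sampler and an FPRAS whenever $d\tanh^2\beta<1$. The exponent depends only on the slack in this inequality. More generally, for independent symmetric couplings, the degree can be replaced by a weighted count of self-avoiding walks. This gives one algorithm for the diluted spin glass on $G(n,d/n)$ up to its Kesten--Stigum threshold, for the Edwards--Anderson model on lattices up to the threshold given by the connective constant, and for the Sherrington--Kirkpatrick model with arbitrary fields at every $\beta<1$.

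The algorithm releases the spins one at a time and runs Glauber dynamics. Its analysis rests on a mean-square version of the self-avoiding-walk recursion for the Hellinger distance, and on a way of transferring this recursion to the dynamics with arbitrarily small loss.
\end{abstract}

\section{Introduction}

The tree of self-avoiding walks, brought into approximate counting by Weitz \cite{Wei}, ties the complexity of sampling from a 2-spin system to the growth of paths in the underlying graph. Sinclair, Srivastava, \v{S}tefankovi\v{c} and Yin \cite{SSSY} showed that the connective constant can replace the maximum degree in this analysis. Bez\'akov\'a, Galanis, Goldberg and \v{S}tefankovi\v{c} \cite{BGGS} carried this over to Glauber dynamics through a weighted count of paths, the branching value, and obtained nearly linear samplers on $G(n,d/n)$. All these arguments add up absolute values of influences, so they end at the uniqueness threshold. We show that, for Ising interactions with random signs, the same count of paths governs sampling with every edge weight \emph{squared}.

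Let $V=\{1,\hdots,n\}$. Given couplings $J=(J_{uv})$ on the pairs of $V$ and fields $h\in\Rb^V$, the Ising distribution on $\{\pm1\}^V$ is
\[
\mu(\sigma)=\frac1Z\exp\Big(\sum_{u<v}J_{uv}\sigma_u\sigma_v+\sum_v h_v\sigma_v\Big),
\]
where $Z$ is the partition function. Suppose that $|J_e|=\beta$ on the edges of a graph of maximum degree $d+1$, and that $J_e=0$ elsewhere. Sampling takes polynomial time when $d\tanh\beta<1$. When $d\tanh\beta>1$, antiferromagnetic instances are intractable unless $\mathsf{NP}=\mathsf{RP}$ \cite{SS,GSV}. The condition $d\tanh\beta<1$ is also, in our parametrisation, the range of the Ising sampler of \cite{BGGS} on $G(n,d/n)$.

For typical instances, the predicted limit is the Kesten--Stigum threshold $d\tanh^2\beta=1$, at which reconstruction on the $d$-ary tree becomes possible \cite{EKPS}. For large $d$ this moves $\beta$ from $1/d$ to $1/\sqrt d$. The standard test cases are \emph{spin glasses}, in which the couplings are independent and each is symmetric about $0$.

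Progress on this prediction has depended on the geometry. For the Sherrington--Kirkpatrick (SK) model, where $J_{uv}\sim N(0,\beta^2/n)$ and the threshold is $\beta=1$, spectral conditions gave rapid mixing for $\beta<1/4$ \cite{EKZ} and then somewhat beyond \cite{AKV}. Sampling in normalised Wasserstein distance is possible for all $\beta<1$ \cite{EMS,Cel}. Very recent work addresses sampling up to criticality \cite{SKcrit} and deterministic counting for $\beta<1$ (see \cite[Section 1.2]{YZ}). On $G(n,d/n)$, Glauber dynamics for the spin glass mixes rapidly when $\beta\sqrt d$ is below a small constant \cite{LMRW}; see \cite{EZ} for unbounded couplings. Zero-freeness methods reach the Kesten--Stigum threshold for the antiferromagnet on sparse random graphs \cite{BHLLR} (see also \cite{CWZ}). Galanis and Zhang \cite{GZ} sample colourings of $G(n,d/n)$ down to non-reconstruction, using tree-like neighbourhoods and a planted model. On lattices, where short cycles are everywhere, the classical results for spin glasses use high-temperature expansions or percolation comparisons \cite{FZ,New,CMM}. To our knowledge, no previous algorithm reaches the Kesten--Stigum threshold on a lattice of dimension at least three, or on general graphs.

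Our main result is that the geometry does not matter. We say that an algorithm \emph{solves} an instance $(J,h)$ to accuracy $\epsilon\in(0,1)$ if it outputs a configuration whose law is within total variation distance $\epsilon$ of $\mu$, together with a number that lies in $[\emm^{-\epsilon}Z,\emm^{\epsilon}Z]$ with probability at least $3/4$. Running times count operations on real numbers.

\begin{theorem}\label{thm:degree}
For every $\eta\in(0,1)$ there are a constant $C$ and a randomised algorithm with the following property. Let $d\geq2$ and $\beta>0$ satisfy $d\tanh^2\beta\leq1-\eta$. Let $G$ be any $n$-vertex graph of maximum degree at most $d+1$, let $h\in\Rb^V$, and let $\delta\in(0,1)$. Give each edge of $G$ the coupling $+\beta$ or $-\beta$, independently and uniformly.

With probability at least $1-\delta$ over the couplings, for every $\epsilon\in(0,1)$, the algorithm solves $(J,h)$ to accuracy $\epsilon$ in time $\big(\frac{2n}{\epsilon\delta}\big)^C$.
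\end{theorem}

The degree in Theorem~\ref{thm:degree} may grow with $n$. As in \cite{SSSY,BGGS}, however, the maximum degree is only a proxy for the growth of paths. To state the general result, call any family of independent symmetric couplings a \emph{spin glass}. Couplings may vanish with positive probability, so this includes random graphs. Put
\[
a_e=\Eb[\tanh^2J_e],\qquad a(p)=\prod_{e\in p}a_e\quad\text{for a path $p$}.
\]
Paths are always self-avoiding. We write $|p|$ for the number of edges of $p$, and allow $|p|=0$.

\begin{definition}\label{def:branch}
For $\eta>0$, the \emph{mean-square branching value} of a vertex $v$ is
\[
S_v(\eta)=\sum_{p\text{ starting at }v}(1+\eta)^{|p|}\,a(p).
\]
For $M\geq1$, the spin glass is \emph{$M$-tame} if $\sum_w a_{vw}\leq M$ for all vertices $v$, and $\Eb[J_e^2\,\emm^{J_e^2/M}]\leq Ma_e$ for all pairs $e$.
\end{definition}

The second part of tameness is a tail condition. It holds for bounded couplings, for Gaussian couplings of bounded variance, and for any dilution of these.

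\begin{theorem}\label{thm:main}
For every $\eta>0$ and $M\geq1$ there are a constant $C$ and a randomised algorithm with the following property. Consider an $M$-tame spin glass on $n$ vertices, fields $h\in\Rb^V$, and numbers $\delta\in(0,1)$ and $S\geq\max_vS_v(\eta)$.

With probability at least $1-\delta$ over the couplings, for every $\epsilon\in(0,1)$, the algorithm on input $J,h,S,\delta,\epsilon$ solves $(J,h)$ to accuracy $\epsilon$ in time $\big(\frac{2nS}{\epsilon\delta}\big)^C$.
\end{theorem}

The fields are arbitrary, but they are fixed before the couplings are drawn. By conditioning, they may also be random and independent of the couplings. Theorem~\ref{thm:main} applies to the three classical spin-glass models.

\begin{corollary}\label{cor:models}
Let $X$ be a fixed symmetric random variable that is bounded or Gaussian. In each of the following cases, for arbitrary fields and with probability at least $1-1/n$, the instance can be solved to every accuracy $\epsilon$ in time $(n/\epsilon)^{O(1)}$.
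\begin{enumerate}
\item \emph{(Viana--Bray.)} The edges of $G(n,d/n)$ carry independent copies of $X$, where $d$ is a constant with $d\,\Eb[\tanh^2X]<1$.
\item \emph{(Edwards--Anderson.)} The edges of an $n$-vertex subgraph of $\Zb^k$ carry independent copies of $X$, and $d_k\,\Eb[\tanh^2X]<1$, where $d_k$ is the connective constant of $\Zb^k$.
\item \emph{(SK with any variance profile.)} The couplings are independent centred Gaussians with $\sum_w\Eb[J_{vw}^2]\leq\beta^2$ for all $v$, where $\beta\in(0,1)$ is a constant.
\end{enumerate}
\end{corollary}

For example, $d_3\leq4.7387$ \cite{PT}, so the $\pm\beta$ model on the cubic lattice is covered for $\beta\leq0.496$. With the same bound on $d_3$, the uniqueness condition stops at about $0.214$.

The starting point of the proof is an inequality for the Gibbs distribution itself. Write $\mu^\pm$ for $\mu$ conditioned on $\sigma_v=\pm1$, and $\mu^\pm_\Lambda$ for its marginal on a set $\Lambda$. The influence of $v$ on $u$ is $\Ic(v\to u)=\mu^+(\sigma_u=1)-\mu^-(\sigma_u=1)$.

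\begin{theorem}\label{thm:static}
For every spin glass, all fields $h$, all vertices $u,v$ and all $\Lambda\subseteq V$,
\[
\Eb\big[\Ic(v\to u)^2\big]\leq\sum_{p:\,v\to u}a(p)
\qquad\text{and}\qquad
\Eb\big[\norm{\mu^+_\Lambda-\mu^-_\Lambda}_{\mathrm{TV}}^2\big]\leq2\sum_{p:\,v\to\Lambda}a(p).
\]
\end{theorem}

The first bound is an equality on trees with zero field. It is a mean-square counterpart of the influence bounds of \cite{CLV,BGGS}, and its proof is short. Changing the spin of $v$ has the same effect on the other vertices as negating all the couplings at $v$. In a Hilbert space, the mean squared effect of negating all the signs is at most the sum of the mean squared effects of negating one. Negating the sign of the edge $vw$ only reweights the two values of $\sigma_w$, so the argument can be repeated at $w$.

Theorem~\ref{thm:static} does not yield an algorithm through spectral independence. That method needs bounds under pinnings that depend on the couplings, and the theorem says nothing about those. We work instead with a version of the Hellinger distance that ignores whatever Glauber dynamics can erase in time $T$. The difficulty is that the dynamics changes at each step of the recursion, and losing a fixed factor per step would move the threshold. We show that the cost of changing the dynamics comes essentially from the modes that relax at time scale about $T$. Averaging over $T$ against a slowly varying weight makes this cost as small as we like. Hypercontractivity keeps all the estimates independent of the degree.

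\subsection{Related ideas and limitations}

Adhikari, Brennecke, von Soosten and Yau \cite{ABSY} bound SK correlations recursively by conditioning on a spin and using the randomness of the couplings at that spin. Their stochastic-calculus argument works for $\beta^2<\log2$. Path bounds resembling Theorem~\ref{thm:static} are known for \emph{planted} couplings through information percolation \cite{PW,AB}. Our couplings are not planted, and on graphs with many short cycles the two laws are far apart. Samplers that build the instance incrementally appear in \cite{Eft,GZ}. Annealing under weak functional inequalities is developed in \cite{HMRW}, and \cite{CFJMYZ} obtains Poincar\'e inequalities for single coordinates by transporting one conditional distribution to the other. Our distance is similar in spirit to the Hellinger--Kantorovich distance \cite{LMS}.

Our running times are polynomial in $n$ and $1/\epsilon$, with a large exponent, whereas those of \cite{BGGS} in the uniqueness regime are nearly linear. We do not bound the mixing time of Glauber dynamics from a worst-case start. Symmetry of the couplings is essential, so the purely antiferromagnetic model is not covered. The threshold is sharp for our main estimate (Remark~\ref{rem:sharp}), and stable algorithms cannot sample the SK model beyond it \cite{EMS}, but we prove no hardness result. A particular graph, such as a low-dimensional lattice, may remain tractable past the threshold.

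\section{Proof outline for Theorem~\ref{thm:main}}\label{sec:outline}

The algorithm is given in Figure~\ref{fig:alg}. It begins with every spin pinned in the direction of its field and releases the spins in order.

\begin{figure}[h]
\begin{mdframed}
\textbf{Algorithm} \textsc{Release}$(J,h,T)$

\medskip
\noindent\textbf{Input:} Couplings $J$, fields $h$, and an integer $T\geq1$.
\begin{description}
\item[1. Initialisation:] Let $\tau_v=+1$ if $h_v\geq0$, and $\tau_v=-1$ otherwise. Set $\sigma=\tau$.
\item[2. Main loop:] For $i=1,\hdots,n$, repeat the following $nT$ times (phase $i$).
\begin{itemize}
\item Choose $u$ uniformly from $\{1,\hdots,i\}$.
\item Resample $\sigma_u$ from $\mu$, given the current values of all other spins.
\end{itemize}
\item[3. Output:] Return $\sigma$.
\end{description}
\end{mdframed}
\caption{\label{fig:alg}The sampler. Phase $i$ runs Glauber dynamics on the first $i$ spins.}
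\end{figure}

Let $\mu_i$ be $\mu$ conditioned on $\sigma_j=\tau_j$ for all $j>i$, and let $p_i=\mu_i(\sigma_i=\tau_i)$. Phase $i$ has to turn $\mu_{i-1}$ into $\mu_i$. The density of $\mu_{i-1}$ with respect to $\mu_i$ is $\mathbf 1[\sigma_i=\tau_i]/p_i$, which depends on one spin only. We therefore need two facts: $p_i$ is not too small, and the dynamics forgets a single spin. The first is proved in Section~\ref{sec:moments}.

\begin{lemma}\label{lem:marginal}
For every $M\geq1$ there is a constant $C_1$ such that $\Eb[1/p_i]\leq C_1$ for every $M$-tame spin glass, all fields, and all $i$.
\end{lemma}

For $U\subseteq V$, let $\mu_{U,h}$ be the Ising distribution on $\{\pm1\}^U$ with fields $h$ and the couplings inside $U$. For a fully supported distribution $\pi$ on $\{\pm1\}^U$, write $\pi(f)$ for the mean of $f$, and put $\bar f=f-\pi(f)$. Let $P_u$ be the operator that resamples the spin at $u$ under $\pi$, and let $L=\sum_{u\in U}(I-P_u)$. The autocorrelation of the spin at $v$ under continuous-time Glauber dynamics is
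\[
\Cs_T(\pi,v)=\pi\big(\bar\sigma_v\,\emm^{-TL}\bar\sigma_v\big).
\]
The second fact is the core of the paper, and is proved in Section~\ref{sec:dynamics}.

\begin{lemma}\label{lem:decay}
For every $\eta>0$ and $M\geq1$ there is $\theta>0$ such that, for every $M$-tame spin glass, all $v\in U\subseteq V$ and all fields $h$,
\[
\Eb\Big[\sup_{T>0}\,T^\theta\,\Cs_T(\mu_{U,h},v)\Big]\leq48\,S_v(\eta).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
On the set $U=\{1,\hdots,i\}$, the distribution $\mu_i$ equals $\mu_{U,h'}$ with $h'_u=h_u+\sum_{j>i}J_{uj}\tau_j$. These fields are independent of the couplings inside $U$, so Lemma~\ref{lem:decay} applies after conditioning on them. By the two lemmas and Markov's inequality, with probability at least $1-\delta$,
\begin{equation}\label{eq:good}
\sum_{i}\frac1{p_i}\leq\frac{2C_1n}{\delta},\qquad
\Cs_T(\mu_i,i)\leq\frac{96nS}{\delta}\,T^{-\theta}\quad\text{for all $i$ and all $T>0$}.
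\end{equation}
Fix couplings satisfying \eqref{eq:good}. This event does not involve $\epsilon$.

One step of phase $i$ has transition operator $P=I-L/i$, where $L$ is taken with respect to $\mu_i$. The operator $L$ is self-adjoint with spectrum in $[0,i]$, and $(1-\lambda/i)^{2nT}\leq\emm^{-T\lambda}$ on this interval. Hence $\mu_i\big((P^{nT}\bar\sigma_i)^2\big)\leq\Cs_T(\mu_i,i)$. The density of $\mu_{i-1}$ with respect to $\mu_i$ is $1+\tau_i\bar\sigma_i/(2p_i)$, so reversibility and Cauchy--Schwarz give
\[
\norm{\mu_{i-1}P^{nT}-\mu_i}_{\mathrm{TV}}\leq\frac{1}{4p_i}\sqrt{\Cs_T(\mu_i,i)}.
\]
The algorithm starts from $\mu_0$, and Markov kernels do not increase total variation distance. Thus, for each $i$, the law of $\sigma$ after phase $i$ is within
\[
\frac{C_1n}{2\delta}\Big(\frac{96nS}{\delta}\Big)^{1/2}T^{-\theta/2}
\]
of $\mu_i$. This is at most $\epsilon$ when $T=\lceil(2nS/(\epsilon\delta))^{C'}\rceil$ for a suitable $C'=C'(\eta,M)$. Since $\mu_n=\mu$ and the running time is $O(n^3T)$, the sampling claim follows.

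For counting, note that $\mu(\tau)=\prod_ip_i$, so $Z$ is the explicit weight of $\tau$ divided by $\prod_ip_i$. By \eqref{eq:good}, each $p_i$ is at least $p_*=\delta/(2C_1n)$. Put $\epsilon'=\epsilon p_*/(4n)$. Run the first $i$ phases with accuracy $\epsilon'$, independently $O(\epsilon'^{-2}\log(2n))$ times, and let $\hat p_i$ be the frequency of the event $\sigma_i=\tau_i$. By Hoeffding's inequality, with probability at least $3/4$ we have $|\hat p_i-p_i|\leq2\epsilon'\leq\epsilon p_i/(2n)$ for all $i$. In that case $\prod_i\hat p_i$ is within a factor $\emm^{\pm\epsilon}$ of $\prod_ip_i$.
\end{proof}

\begin{remark}\label{rem:sharp}
When $d\tanh^2\beta<1$, Lemma~\ref{lem:decay} gives decay that is uniform over all graphs of maximum degree $d+1$. No such bound holds when $d\tanh^2\beta>1$, by a standard argument (cf.\ \cite{BKMP}). Take the $d$-ary tree of depth $r$ with zero field, and put $t=\tanh\beta$. Relabelling spins makes all the couplings positive. The sum $g$ of the leaf spins has covariance $(dt)^r$ with the root and variance $O((dt)^{2r})$, while $\mu(gLg)\leq d^r=o((dt)^{2r})$. So a constant part of the spectral measure of the root spin tends to $0$ as $r\to\infty$.
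\end{remark}

\section{Mean-square influences via branching values}\label{sec:static}

This section sets up the recursion and proves Theorem~\ref{thm:static}. For $p,q\geq0$, let
\[
\Phi(p,q)=(\sqrt p-\sqrt q)^2.
\]
Summing $\Phi$ over the points of a finite space gives the squared Hellinger distance.

\subsection{The couplings at one vertex}\label{sec:cavity}

The following notation is used for the rest of the paper. Fix $v\in U\subseteq V$ and fields $h$. Let $U'=U\setminus\{v\}$ and $\nu=\mu_{U',h}$. For $w\in U'$, let $t_w=\tanh|J_{vw}|$, and let $x_w$ be the sign of $J_{vw}$ (a fair coin if $J_{vw}=0$). The vector $x$ is uniform on $\{\pm1\}^{U'}$ and independent of $\nu$ and the $t_w$. We write $\Eb_x$ for expectation over $x$ alone, and $x^w$ for $x$ with coordinate $w$ negated. Define
\[
W_x(\sigma)=\prod_{w\in U'}(1+x_wt_w\sigma_w),\qquad\rho_x=\frac{W_x}{\nu(W_x)}.
\]
Since $\emm^{Js}=(1+s\tanh J)\cosh J$ for $s=\pm1$,
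\begin{equation}\label{eq:antipodal}
\text{under $\mu_{U,h}$, the law of $\sigma_{U'}$ given $\sigma_v=\pm1$ is $\rho_{\pm x}\,\nu$.}
\end{equation}
The two conditional distributions thus sit at opposite corners of a cube. We compare opposite corners with adjacent ones by Enflo's inequality \cite{Enf}.

\begin{fact}\label{fact:enflo}
For every map $F$ from $\{\pm1\}^{U'}$ to a Hilbert space,
\[
\Eb_x\norm{F(x)-F(-x)}^2\leq\sum_{w\in U'}\Eb_x\norm{F(x)-F(x^w)}^2.
\]
\end{fact}
\begin{proof}
In terms of Fourier coefficients, the left side is $4\sum_{|A|\text{ odd}}\lVert\hat F(A)\rVert^2$ and the right side is $4\sum_A|A|\,\lVert\hat F(A)\rVert^2$.
\end{proof}

To describe adjacent corners, fix $x$ and $w\in U'$, and put $t=t_w$. Let $W'$ be the product $W_x$ with the factor for $w$ omitted, and set
\begin{equation}\label{eq:pi}
\rho=\frac{W'}{\nu(W')},\qquad\pi_w=\rho\,\nu,\qquad m=\pi_w(\sigma_w),\qquad\gamma=\frac{1-m^2}{1-t^2m^2}\in(0,1].
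\end{equation}
Then $\pi_w=\mu_{U',h'}$, where $h'_u=h_u+J_{vu}$ for $u\neq w$ and $h'_w=h_w$. \emph{The fields $h'$ are independent of the couplings inside $U'$}, and this is what allows an induction. Let $\pi_w^\pm$ be $\pi_w$ conditioned on $\sigma_w=\pm1$. The densities $\rho_x$ and $\rho_{x^w}$ are, in some order, the two functions $\rho\,(1\pm t\sigma_w)/(1\pm tm)$. The corresponding distributions are therefore
\begin{equation}\label{eq:mixtures}
b_\pm\,\pi_w^++(1-b_\pm)\,\pi_w^-,\qquad\text{where } b_\pm=\frac{(1+m)(1\pm t)}{2(1\pm tm)}.
\end{equation}

\begin{lemma}\label{lem:contract}
We have $b_+-b_-=t\gamma$. Moreover, for all $P,Q\geq0$,
\[
\Phi\big(b_+P+(1-b_+)Q,\ b_-P+(1-b_-)Q\big)\leq t^2\gamma\,\Phi(P,Q).
\]
\end{lemma}
\begin{proof}
Since $1-b_\pm=\frac{(1-m)(1\mp t)}{2(1\pm tm)}$, we have
\[
r_1:=\sqrt{b_+(1-b_-)}=\tfrac{1+t}2\sqrt\gamma,\qquad r_2:=\sqrt{b_-(1-b_+)}=\tfrac{1-t}2\sqrt\gamma.
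\]
Hence $b_+-b_-=r_1^2-r_2^2=t\gamma$. Call the two mixtures $p$ and $q$. By Cauchy--Schwarz, $\sqrt p\geq r_1\sqrt P+r_2\sqrt Q$ and $\sqrt q\geq r_2\sqrt P+r_1\sqrt Q$. Adding these gives $\sqrt p+\sqrt q\geq\sqrt\gamma(\sqrt P+\sqrt Q)$. Apart from the trivial case $P=Q=0$, it follows that
\[
|\sqrt p-\sqrt q|=\frac{t\gamma\,|P-Q|}{\sqrt p+\sqrt q}\leq t\sqrt\gamma\,\big|\sqrt P-\sqrt Q\big|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:static}}

For $v\in U$, consider the two laws of $\sigma_{\Lambda\cap U}$ under $\mu_{U,h}$ given $\sigma_v=\pm1$. Let $H(U,v)$ be the supremum over $h$ of their expected squared Hellinger distance. If $v\in\Lambda$, then $H(U,v)=2$.

If $v\notin\Lambda$, let $F(x)$ be the entrywise square root of the law of $\sigma_{\Lambda\cap U}$ under $\rho_x\nu$. By \eqref{eq:antipodal}, the squared distance in question is $\norm{F(x)-F(-x)}_2^2$. By \eqref{eq:mixtures} and Lemma~\ref{lem:contract}, $\norm{F(x)-F(x^w)}_2^2$ is at most $t_w^2$ times the squared Hellinger distance between the laws of $\sigma_{\Lambda\cap U}$ under $\pi_w^+$ and $\pi_w^-$. Given the couplings at $v$, the latter has expectation at most $H(U',w)$. Fact~\ref{fact:enflo} now yields
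\[
H(U,v)\leq\sum_{w\in U'}a_{vw}\,H(U',w).
\]
Induction on $|U|$ gives $H(V,v)\leq2\sum_{p:v\to\Lambda}a(p)$. The second bound follows, because $\norm{\pi-\pi'}_{\mathrm{TV}}^2\leq\sum_\sigma\Phi(\pi(\sigma),\pi'(\sigma))$ for any two distributions.

For the first bound, note that $\Ic(u\to u)=1$. If $v\neq u$, take the scalar function $F(x)=(\rho_x\nu)(\sigma_u=1)$. By \eqref{eq:mixtures} and Lemma~\ref{lem:contract}, $|F(x)-F(x^w)|$ equals $t_w\gamma$ times the absolute influence of $w$ on $u$ under $\pi_w$. The same induction applies. \qed

\section{From Hellinger distance to Glauber dynamics}\label{sec:dynamics}

We now prove Lemma~\ref{lem:decay}. In the previous section the observation was the restriction to $\Lambda$. Here it is the result of running Glauber dynamics for $\nu$, which is also independent of $x$. The new work is to compare this dynamics with those for $\mu_{U,h}$ and $\pi_w$.

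\subsection{Preliminaries}

\paragraph{Dirichlet forms.}
For a positive measure $\pi$ on $\{\pm1\}^U$, not necessarily normalised, let
\[
\Ec_\pi(f,g)=\sum_{\{\sigma,\sigma'\}}\frac{\pi(\sigma)\pi(\sigma')}{\pi(\sigma)+\pi(\sigma')}\big(f(\sigma)-f(\sigma')\big)\big(g(\sigma)-g(\sigma')\big),
\]
where the sum is over the edges of the hypercube. The fraction is the \emph{conductance} of the edge. We put $\Ec_\pi(f)=\Ec_\pi(f,f)$, and $\Ec_\pi(\phi)=\Ec_\pi(\phi_1)+\Ec_\pi(\phi_2)$ if $\phi$ takes values in $\Rb^2$. Conductances are increasing and homogeneous of degree one in $\pi$. If $\pi$ is a distribution, then $\Ec_\pi(f,g)=\pi(fLg)$.

For a distribution $\pi$ and $T>0$, let $R=(I+TL)^{-1}$. This is a self-adjoint Markov operator: it runs the dynamics for an exponential time of mean $T$. Since $f-Rf=TLRf$,
\begin{equation}\label{eq:resolvent}
\pi(fg)=\pi\big((Rf)\,g\big)+T\Ec_\pi(Rf,g).
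\end{equation}
We use two positive semidefinite quadratic forms, both of which vanish on constants:
\[
\Vs^\pi_T(f)=\pi(\bar f\,R\bar f),\qquad\Bs^\pi_T(f)=T\Ec_\pi(Rf).
\]
They weight an eigenvalue $\lambda>0$ of $L$ by $\frac1{1+T\lambda}$ and $\frac{T\lambda}{(1+T\lambda)^2}$, respectively. So $\Vs_T$ sees all modes that survive until time $T$, while $\Bs_T$ sees those that relax at about time $T$. The variance of $Rf$ is at most $\Vs^\pi_T(f)$, and $\Cs_T(\pi,v)\leq\Vs_T^\pi(\sigma_v)$. Completing the square gives
\begin{equation}\label{eq:variational}
\Vs^\pi_T(f)=\max_g\big\{2\pi(\bar fg)-\pi(g^2)-T\Ec_\pi(g)\big\},
\end{equation}
with the maximum attained at $g=R\bar f$.

\paragraph{Averaging over time scales.}
Fix $\theta\in(0,1/8]$. For a nonnegative function $T\mapsto G_T$, let
\[
\norm{G}_\theta=\theta\int_0^\infty G_T\,T^{\theta-1}\,dT.
\]
If $G$ is nonincreasing, then $T^\theta G_T\leq\norm G_\theta$ for all $T$. Replacing $G_T$ by $G_{cT}$ multiplies $\norm G_\theta$ by $c^{-\theta}$. Finally, $\Bs^\pi_T(f)=-T\frac{d}{dT}\Vs^\pi_T(f)$, and $\Vs^\pi_T(f)=O(1/T)$ as $T\to\infty$. Integration by parts therefore gives
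\begin{equation}\label{eq:band}
\norm{\Bs^\pi(f)}_\theta=\theta\,\norm{\Vs^\pi(f)}_\theta.
\end{equation}
The factor $\theta$ in \eqref{eq:band} is what will make the error terms small.

\paragraph{Moments in the signs.}
In the setting of Section~\ref{sec:cavity}, let $\kappa=\sum_{w\in U'}\log\cosh J_{vw}$. The letter $K$ denotes a quantity $\emm^{C(1+\kappa)}$, where $C$ is an absolute constant that may change from one occurrence to the next. Since $\prod_w(1-t_w^2)=\emm^{-2\kappa}$,
\begin{equation}\label{eq:K}
\sum_wt_w^2\leq2\kappa\qquad\text{and}\qquad\frac1{1-t_w}\leq2\emm^{2\kappa}\leq K.
\end{equation}
For $A\subseteq U'$, write $t_A=\prod_{w\in A}t_w$ and $\chi_A(\sigma)=\prod_{w\in A}\sigma_w$. The next two lemmas are proved in Section~\ref{sec:moments}.

\begin{lemma}\label{lem:decouple}
The following hold.
\begin{enumerate}
\item For all $k\geq1$ and all $\sigma$, both $\Eb_x[W_x(\sigma)^{\pm k}]$ and $\Eb_x[\nu(W_x)^{\pm k}]$ are at most $\emm^{2k^2\kappa}$.
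\item Let $\Qc$ be a positive semidefinite quadratic form and let $f$ be a function, neither depending on $x$. For every function $Y\geq0$ of $x$,
\[
\Eb_x\big[Y\,\Qc(W_xf)\big]\leq\big(\Eb_x[Y^2]\big)^{1/2}\sum_{A\subseteq U'}3^{|A|}\,t_A^2\,\Qc(\chi_Af).
\]
\end{enumerate}
Both parts also hold for $W'$ in place of $W_x$, with the sum restricted to $A\not\ni w$.
\end{lemma}

\begin{lemma}\label{lem:tame}
For all $C,M\geq1$ there is $M'$ such that, in every $M$-tame spin glass, $\Eb[\emm^{C\kappa}]\leq M'$ and $\Eb[\emm^{C\kappa}t_w^2]\leq M'a_{vw}$ for all $w\in U'$.
\end{lemma}

\subsection{The Hellinger distance at time scale $T$}

Let
\[
\Kc=\big\{(\phi_1,\phi_2)\in\Rb^2\ \big|\ \phi_1p+\phi_2q\leq\Phi(p,q)\text{ for all }p,q\geq0\big\}.
\]
This set is convex and contains the origin. It consists of the points with $\phi_1,\phi_2<1$ and $(1-\phi_1)(1-\phi_2)\geq1$.

\begin{definition}\label{def:D}
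Let $\pi$ be a fully supported distribution on $\{\pm1\}^U$, let $v\in U$, and let $\pi^\pm$ be $\pi$ conditioned on $\sigma_v=\pm1$. For $T>0$, set
\[
\Ds_T(\pi,v)=\sup_{\phi:\{\pm1\}^U\to\Kc}\big\{\pi^+(\phi_1)+\pi^-(\phi_2)-T\Ec_{\pi^++\pi^-}(\phi)\big\}.
\]
\end{definition}

Without the last term, this is the dual formula for the squared Hellinger distance. The last term penalises tests that vary quickly under the dynamics. Note that $0\leq\Ds_T\leq2$. The quantity for our induction is
\[
\Gamma(U,v)=\sup\big\{\Eb\norm{\Ds(\mu_{U_0,h},v)}_\theta\ \big|\ v\in U_0\subseteq U,\ h\in\Rb^{U_0}\big\},
\]
which is increasing in $U$. It controls single spins and also their products, as the next two lemmas show.

\begin{lemma}\label{lem:VD}
In the setting of Definition~\ref{def:D}, $\Vs^\pi_T(\sigma_v)\leq16\,\Ds_T(\pi,v)$.
\end{lemma}
\begin{proof}
Let $p=\pi(\sigma_v=1)$, $q=1-p$ and $g=R\bar\sigma_v$, so that $|g|\leq2$. We have $\pi(\bar\sigma_vg)=2pq\,(\pi^+(g)-\pi^-(g))$ and $\pi\geq pq\,(\pi^++\pi^-)$. By \eqref{eq:variational},
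\[
\Vs^\pi_T(\sigma_v)\leq pq\,\Big[\pi^+(4g-g^2)+\pi^-(-4g-g^2)-T\Ec_{\pi^++\pi^-}(g)\Big].
\]
Put $\phi=\frac1{64}(4g-g^2,\,-4g-g^2)$. Then $\phi_1,\phi_2<1$ and $(1-\phi_1)(1-\phi_2)=(1+g^2/64)^2-g^2/256\geq1$, so $\phi$ takes values in $\Kc$. As a function of $g\in[-2,2]$, $\phi$ is $\frac18$-Lipschitz, and so $\Ec_{\pi^++\pi^-}(g)\geq64\,\Ec_{\pi^++\pi^-}(\phi)$. The bracket is therefore at most $64\,\Ds_T(\pi,v)$, and $pq\leq1/4$.
\end{proof}

\begin{lemma}\label{lem:products}
For $\nu=\mu_{U',h}$ and $A\subseteq U'$, we have $\Eb\norm{\Vs^\nu(\chi_A)}_\theta\leq16\cdot4^{|A|}\sum_{w\in A}\Gamma(U',w)$.
\end{lemma}
\begin{proof}
Let $A=\{w_1,\hdots,w_j\}$. Reveal these spins in order, and write $\bar\chi_A=f_1+\cdots+f_j$ as the sum of the martingale differences. For an assignment $\omega$ to $w_1,\hdots,w_{i-1}$, let $\nu^\omega$ be the conditional law of the remaining spins. On the event $\omega$ we have $f_i=c_\omega(\sigma_{w_i}-\nu^\omega(\sigma_{w_i}))$ with $|c_\omega|\leq1$.

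Dropping the hypercube edges in the directions $w_1,\hdots,w_{i-1}$ gives $\Ec_\nu(g)\geq\sum_\omega\nu(\omega)\Ec_{\nu^\omega}(g)$. So \eqref{eq:variational} implies $\Vs_T^\nu(f_i)\leq\sum_\omega\nu(\omega)\Vs_T^{\nu^\omega}(\sigma_{w_i})$. By Cauchy--Schwarz, Lemma~\ref{lem:VD} and the bound $\nu(\omega)\leq1$,
\[
\Vs^\nu_T(\chi_A)\leq j\sum_{i=1}^j\Vs_T^\nu(f_i)\leq16j\sum_{i=1}^j\sum_\omega\Ds_T(\nu^\omega,w_i).
\]
For each fixed $\omega$, the law $\nu^\omega$ is an Ising distribution on a subset of $U'$, with fields independent of the couplings inside that subset. Hence $\Eb\norm{\Ds(\nu^\omega,w_i)}_\theta\leq\Gamma(U',w_i)$. There are at most $2^j$ choices of $\omega$, and $j2^j\leq4^j$.
\end{proof}

\subsection{Changing the dynamics}

We return to the notation of Section~\ref{sec:cavity}. From now on, $R$, $\Vs_T$ and $\Bs_T$ are taken with respect to $\nu$, so they do not depend on $x$. Define
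\[
F_T(x)=\sqrt{R\rho_x}\in L^2(\nu).
\]
The first lemma bounds $\Ds_T$ at $v$ by a distance between opposite corners of the cube.

\begin{lemma}\label{lem:forward}
Let $Y=\sqrt{\nu(W_x)\nu(W_{-x})}$. For all $T>0$,
\[
\Ds_T(\mu_{U,h},v)\leq\norm{F_T(x)-F_T(-x)}^2+KY\big(\Bs_T(\rho_x)+\Bs_T(\rho_{-x})\big)+\min\{2,1/T\}.
\]
\end{lemma}
\begin{proof}
Write $\rho_\pm=\rho_{\pm x}$, and define the functions
\[
\lambda=\frac{\rho_+}{\rho_++\rho_-},\qquad c=\frac{\rho_+\rho_-}{\rho_++\rho_-}.
\]
The product $\rho_+\rho_-$ is the constant $\emm^{-2\kappa}/Y^2$, so $1/(\rho_++\rho_-)\leq KY$. It follows that
\begin{equation}\label{eq:weights}
\lambda\leq KY\rho_+,\qquad1-\lambda\leq KY\rho_-,\qquad\lambda(1-\lambda)\leq KYc.
\end{equation}
Take any $\phi:\{\pm1\}^U\to\Kc$. Let $\phi^\pm$ be its restrictions to $\sigma_v=\pm1$, viewed as functions on $\{\pm1\}^{U'}$, and let $\psi=\phi^+-\phi^-$. By \eqref{eq:antipodal}, the energy in Definition~\ref{def:D} equals
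\[
\Ec:=\Ec_{\rho_+\nu}(\phi^+)+\Ec_{\rho_-\nu}(\phi^-)+\nu(c\,|\psi|^2).
\]
The function $\hat\phi=\lambda\phi^++(1-\lambda)\phi^-$ takes values in $\Kc$, by convexity. We claim that
\begin{equation}\label{eq:energy}
\Ec_\nu(\hat\phi)\leq KY\,\Ec.
\end{equation}

To see this, consider a hypercube edge $\{\sigma,\sigma'\}$ in direction $w$, and write $\nabla f=f(\sigma)-f(\sigma')$. Then $\nabla\hat\phi=\lambda(\sigma)\nabla\phi^++(1-\lambda(\sigma))\nabla\phi^-+(\nabla\lambda)\,\psi(\sigma')$, so
\begin{equation}\label{eq:leibniz}
|\nabla\hat\phi|^2\leq2\lambda(\sigma)|\nabla\phi^+|^2+2(1-\lambda(\sigma))|\nabla\phi^-|^2+2(\nabla\lambda)^2|\psi(\sigma')|^2.
\end{equation}
Along this edge, each of $\rho_\pm$ changes by a factor of at most $\frac{1+t_w}{1-t_w}\leq K$. So the conductance under $\rho_\pm\nu$ is at least $\rho_\pm(\sigma)/K$ times the conductance under $\nu$. By \eqref{eq:weights}, the first two terms of \eqref{eq:leibniz} contribute at most $KY\Ec$ to $\Ec_\nu(\hat\phi)$.

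For the third term, the odds $\lambda/(1-\lambda)$ change along the edge by a factor $r^{\pm1}$, where $r=(\frac{1+t_w}{1-t_w})^2$. Hence $|\nabla\lambda|\leq(r-1)\lambda(\sigma')(1-\lambda(\sigma'))$. Since $r-1=4t_w/(1-t_w)^2$, the bounds \eqref{eq:K} and \eqref{eq:weights} give $(\nabla\lambda)^2\leq KYt_w^2\,c(\sigma')$. The conductance under $\nu$ is at most $\nu(\sigma')$. So the edges in direction $w$ contribute at most $KYt_w^2\,\nu(c|\psi|^2)$. Summing over $w$ and using \eqref{eq:K} proves \eqref{eq:energy}.

The linear part of the objective in Definition~\ref{def:D} is
\[
\nu(\rho_+\phi_1^++\rho_-\phi_2^-)=\nu(\rho_+\hat\phi_1+\rho_-\hat\phi_2)+\nu\big(c\,(\psi_1-\psi_2)\big).
\]
Since $c\leq(\rho_++\rho_-)/4$, we have $\nu(c)\leq1/2$. By Cauchy--Schwarz, the last term is at most $\sqrt\Ec\leq\frac12T\Ec+\frac1{2T}$. For the other term, \eqref{eq:resolvent} gives
\begin{align*}
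\nu(\rho_+\hat\phi_1+\rho_-\hat\phi_2)&=\nu\big(\hat\phi_1R\rho_++\hat\phi_2R\rho_-\big)+T\Ec_\nu(R\rho_+,\hat\phi_1)+T\Ec_\nu(R\rho_-,\hat\phi_2)\\
&\leq\nu\big(\Phi(R\rho_+,R\rho_-)\big)+\big(\Bs_T(\rho_+)+\Bs_T(\rho_-)\big)^{1/2}\big(T\Ec_\nu(\hat\phi)\big)^{1/2}\\
&\leq\norm{F_T(x)-F_T(-x)}^2+KY\big(\Bs_T(\rho_+)+\Bs_T(\rho_-)\big)+\tfrac12T\Ec,
\end{align*}
where we used the definition of $\Kc$ and then \eqref{eq:energy}. Subtracting $T\Ec$ and taking the supremum over $\phi$ gives the stated bound with $1/(2T)$ as its last term. Since $\Ds_T\leq2$, the lemma follows.
\end{proof}

The second lemma bounds a distance between adjacent corners by $\Ds$ at a neighbour of $v$. Its leading coefficient must be exact, so we build the test function from the tangent lines of the relevant convex function.

\begin{lemma}\label{lem:backward}
Let $w\in U'$ have $t=t_w>0$. Let $\rho,\pi_w,m,\gamma$ be as in \eqref{eq:pi}, and put $\zeta=\rho\,(\sigma_w-m)$. For all $T>0$ and $s\in(0,1/2]$,
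\[
\frac{\norm{F_T(x)-F_T(x^w)}^2}{t^2}\leq\gamma\,\Ds_{\gamma^2T}(\pi_w,w)+Ks\,\Vs_T(\rho)+\frac{KT}{s^2}\big(\Ec_{\nu+\pi_w}(R\rho)+\Ec_{\nu+\pi_w}(R\zeta)\big).
\]
\end{lemma}
\begin{proof}
On the interval $\Xi=[-1-m,\,1-m]$, define
\[
p(\xi)=1+\frac{t\xi}{1+tm},\qquad q(\xi)=1-\frac{t\xi}{1-tm},\qquad g(\xi)=\frac{\Phi(p(\xi),q(\xi))}{t^2}.
\]
Both $p$ and $q$ are at least $(1-t)/2$ on $\Xi$. Differentiating twice and using \eqref{eq:K},
\begin{equation}\label{eq:gpp}
0<g''=\frac{2}{(1-t^2m^2)^2\,(pq)^{3/2}}\leq\frac{16}{(1-t)^5}\leq K.
\end{equation}
Let $y=R\rho$ and $z=R\zeta$. As $R$ is a Markov operator, $y>0$ and $z/y\in\Xi$ everywhere. The densities $\rho_x,\rho_{x^w}$ are, in some order, $\rho+\frac t{1+tm}\zeta$ and $\rho-\frac t{1-tm}\zeta$. Hence the left side of the lemma equals $\nu(y\,g(z/y))$.

\smallskip
\emph{Tangent lines.} Define the following functions of the configuration:
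\[
\xi_0=\frac z{\max\{y,s\}}\in\Xi,\qquad\alpha_1=g'(\xi_0),\qquad\alpha_0=g(\xi_0)-\xi_0\,g'(\xi_0).
\]
Thus $\ell(\xi)=\alpha_0+\alpha_1\xi$ is the tangent to $g$ at $\xi_0$. Since $|z|\leq2y$, we have $|\nabla\xi_0|\leq(|\nabla z|+2|\nabla y|)/s$ along every hypercube edge. By \eqref{eq:gpp},
\begin{equation}\label{eq:lip}
|\nabla\alpha_0|+|\nabla\alpha_1|\leq\frac Ks\big(|\nabla y|+|\nabla z|\big).
\end{equation}
The difference $y\,g(z/y)-(\alpha_0y+\alpha_1z)$ vanishes where $y\geq s$. Where $y<s$, it is at most $Ks$ by \eqref{eq:gpp}, and there $(y-1)^2\geq1/4$. Also, $\nu((y-1)^2)$ is the variance of $R\rho$. Therefore
\begin{equation}\label{eq:step1}
\nu\big(y\,g(z/y)\big)\leq\nu(\alpha_0y+\alpha_1z)+Ks\,\Vs_T(\rho).
\end{equation}
Next, \eqref{eq:resolvent} and \eqref{eq:lip} give
\begin{align}
\nu(\alpha_0y+\alpha_1z)&=\nu(\alpha_0\rho+\alpha_1\zeta)-T\Ec_\nu(y,\alpha_0)-T\Ec_\nu(z,\alpha_1)\notag\\
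&\leq\nu(\alpha_0\rho+\alpha_1\zeta)+\frac{KT}s\big(\Ec_\nu(y)+\Ec_\nu(z)\big).\label{eq:step2}
\end{align}

\smallskip
\emph{The test function.} Let
\[
\phi=\frac1\gamma\Big(\frac{1+m}2\,\ell(1-m),\ \frac{1-m}2\,\ell(-1-m)\Big).
\]
We check that $\phi$ takes values in $\Kc$. For $\xi\in\Xi$, put $P=1+\frac\xi{1+m}$ and $Q=1-\frac\xi{1-m}$. Then $p(\xi)$ and $q(\xi)$ are the two mixtures of $P$ and $Q$ in Lemma~\ref{lem:contract}. Since $\ell$ is affine and $g$ is convex, that lemma gives
\[
\phi_1P+\phi_2Q=\frac{\ell(\xi)}\gamma\leq\frac{g(\xi)}\gamma\leq\Phi(P,Q).
\]
As $\xi$ ranges over $\Xi$, the point $(P,Q)$ traces a segment joining the two positive axes. By homogeneity, $\phi_1P+\phi_2Q\leq\Phi(P,Q)$ for all $P,Q\geq0$, as required.

Since $\pi_w(\sigma_w=\pm1)=\frac{1\pm m}2$,
\[
\gamma\big(\pi_w^+(\phi_1)+\pi_w^-(\phi_2)\big)=\pi_w\big(\alpha_0+\alpha_1(\sigma_w-m)\big)=\nu(\alpha_0\rho+\alpha_1\zeta).
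\]
Using $\phi$ in Definition~\ref{def:D} at time $\gamma^2T$, we obtain
\begin{equation}\label{eq:step3}
\nu(\alpha_0\rho+\alpha_1\zeta)\leq\gamma\,\Ds_{\gamma^2T}(\pi_w,w)+T\,\Ec_{\gamma(\pi_w^++\pi_w^-)}(\gamma\phi).
\end{equation}
The factor $\gamma$ compensates for a possibly tiny marginal at $w$:
\[
\gamma(\pi_w^++\pi_w^-)=\frac{2\gamma}{1+m\sigma_w}\,\pi_w\leq\frac4{1-t^2}\,\pi_w\leq K\pi_w.
\]
Moreover, each coordinate of $\gamma\phi$ is a linear combination of $\alpha_0$ and $\alpha_1$ with constant coefficients in $[-1,1]$. By \eqref{eq:lip}, the last term of \eqref{eq:step3} is at most $KTs^{-2}(\Ec_{\pi_w}(y)+\Ec_{\pi_w}(z))$. Combining \eqref{eq:step1}--\eqref{eq:step3} proves the lemma.
\end{proof}

\subsection{The recursion}

\begin{lemma}\label{lem:recursion}
For every $M\geq1$ there is $M''$ such that, for every $M$-tame spin glass, all $\theta\in(0,1/8]$ and all $v\in U\subseteq V$,
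\[
\Gamma(U,v)\leq3+\big(1+M''\theta^{1/3}\big)\sum_{w\in U\setminus\{v\}}a_{vw}\,\Gamma(U\setminus\{v\},w).
\]
\end{lemma}
\begin{proof}
The right side is increasing in $U$, so it suffices to bound $\Eb\norm{\Ds(\mu_{U,h},v)}_\theta$ for each $h$. We apply Lemma~\ref{lem:forward}, then Fact~\ref{fact:enflo} to $F_T$, and then Lemma~\ref{lem:backward} with $s=\theta^{1/3}$. Vertices with $t_w=0$ contribute nothing. All error terms will be expressed through
\[
N_A=\norm{\Vs(\chi_A)}_\theta,\qquad N=\sum_{A\subseteq U'}6^{|A|}\,t_A^2\,N_A.
\]
The weights below are sums of boundedly many products of bounded powers of the variables in Lemma~\ref{lem:decouple}(1). By H\"older's inequality, each has second moment at most $K$ under $\Eb_x$.

\smallskip
\emph{The error in Lemma~\ref{lem:forward}.} We have $\Bs_T(\rho_x)=\nu(W_x)^{-2}\Bs_T(W_x)$. Apply Lemma~\ref{lem:decouple}(2) with weight $Y\nu(W_x)^{-2}$, and use the symmetry $x\mapsto-x$. This gives
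\[
\Eb_x\big[Y\big(\Bs_T(\rho_x)+\Bs_T(\rho_{-x})\big)\big]\leq K\sum_A3^{|A|}t_A^2\,\Bs_T(\chi_A).
\]
By \eqref{eq:band}, the norm $\norm\cdot_\theta$ of the right side is at most $K\theta N$. Also, $\norm{\min\{2,1/T\}}_\theta\leq2+\frac\theta{1-\theta}\leq3$.

\smallskip
\emph{The errors in Lemma~\ref{lem:backward}.} Fix $w$. Lemma~\ref{lem:decouple}(2) with weight $\nu(W')^{-2}$ gives
\[
\Eb_x[\Vs_T(\rho)]\leq K\sum_{A\not\ni w}3^{|A|}t_A^2\,\Vs_T(\chi_A).
\]
The form $\Ec_{\nu+\pi_w}$ depends on $x$, so we treat it one hypercube edge $\{\sigma,\sigma'\}$ at a time. The conductance under $\nu+\pi_w$ is at most $1+\rho(\sigma)+\rho(\sigma')$ times the conductance under $\nu$. Since $|m|\leq1$,
\[
(\nabla R\rho)^2+(\nabla R\zeta)^2\leq\frac{3}{\nu(W')^2}\Big((\nabla RW')^2+\big(\nabla R(W'\sigma_w)\big)^2\Big).
\]
Apply Lemma~\ref{lem:decouple}(2) to the form $\Qc(f)=(\nabla Rf)^2$, with weight $(1+\rho(\sigma)+\rho(\sigma'))\,\nu(W')^{-2}$. Summing over the edges against the conductances of $\nu$ gives
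\[
\Eb_x\big[T\Ec_{\nu+\pi_w}(R\rho)+T\Ec_{\nu+\pi_w}(R\zeta)\big]\leq K\sum_{A\not\ni w}3^{|A|}t_A^2\big(\Bs_T(\chi_A)+\Bs_T(\chi_{A\cup\{w\}})\big).
\]
Now integrate over $T$, using \eqref{eq:band} and $\theta/s^2=s$. After multiplying by $t_w^2$ and summing over $w$, the errors total at most
\[
K\theta^{1/3}\sum_wt_w^2\sum_{A\not\ni w}3^{|A|}t_A^2\big(N_A+N_{A\cup\{w\}}\big)\leq K\theta^{1/3}\sum_A(2\kappa+|A|)\,3^{|A|}t_A^2N_A\leq K\theta^{1/3}N.
\]

\smallskip
\emph{The main term.} The number $\gamma\in(0,1]$ does not depend on $T$. So the function $T\mapsto\gamma\,\Ds_{\gamma^2T}(\pi_w,w)$ has norm $\gamma^{1-2\theta}\norm{\Ds(\pi_w,w)}_\theta\leq\norm{\Ds(\pi_w,w)}_\theta$. Altogether,
\begin{equation}\label{eq:combined}
\Eb_x\norm{\Ds(\mu_{U,h},v)}_\theta\leq3+\sum_wt_w^2\,\Eb_x\norm{\Ds(\pi_w,w)}_\theta+K\theta^{1/3}N.
\end{equation}

Next, average \eqref{eq:combined} over the couplings inside $U'$, keeping the $t_w$ (and hence $K$) fixed. For each $x$ the fields of $\pi_w$ are deterministic, so $\norm{\Ds(\pi_w,w)}_\theta$ has mean at most $\Gamma(U',w)$. By Lemma~\ref{lem:products} and \eqref{eq:K}, the mean of $N$ is at most
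\[
16\sum_A24^{|A|}t_A^2\sum_{w\in A}\Gamma(U',w)\leq384\prod_{u\in U'}(1+24t_u^2)\sum_wt_w^2\,\Gamma(U',w)\leq K\sum_wt_w^2\,\Gamma(U',w).
\]
The resulting bound is $3+(1+K\theta^{1/3})\sum_wt_w^2\,\Gamma(U',w)$. Finally, average over the $t_w$. We have $\Eb[t_w^2]=a_{vw}$, and Lemma~\ref{lem:tame} gives $\Eb[Kt_w^2]\leq M''a_{vw}$ for some $M''$ depending only on $M$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Choose $\theta\in(0,1/8]$ with $M''\theta^{1/3}\leq\eta$. By Lemma~\ref{lem:recursion} and induction on $|U|$, $\Gamma(U,v)$ is at most $3\sum_p(1+\eta)^{|p|}a(p)$, where $p$ ranges over the paths in $U$ that start at $v$. So $\Gamma(U,v)\leq3S_v(\eta)$. Let $\pi=\mu_{U,h}$. Since $\Vs^\pi_T(\sigma_v)$ is nonincreasing in $T$, Lemma~\ref{lem:VD} gives, for all $T>0$,
\[
T^\theta\,\Cs_T(\pi,v)\leq T^\theta\,\Vs^\pi_T(\sigma_v)\leq\norm{\Vs^\pi(\sigma_v)}_\theta\leq16\norm{\Ds(\pi,v)}_\theta.
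\]
Take the supremum over $T$, and then the expectation.
\end{proof}

\section{Proofs for the specific models}

We first check the tail condition in Definition~\ref{def:branch}. If $|J_e|\leq B$, then $J_e^2\leq(B/\tanh B)^2\tanh^2J_e$, so the condition holds once $M$ is large in terms of $B$. If $J_e$ is Gaussian with variance $r\leq B$, then $\Eb[J_e^2\emm^{J_e^2/M}]=r(1-2r/M)^{-3/2}$ for $M>2B$. In this case $a_e\geq c_Br$ for some $c_B>0$, so the same conclusion holds. Setting $J_e$ to zero independently with some probability multiplies both sides of the condition by the same factor.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Since $d\geq2$, we have $\tanh^2\beta\leq1/2$ and $\sum_wa_{vw}\leq(d+1)/d\leq3/2$. So the spin glass is $M$-tame for an absolute constant $M$. At most $\frac32d^\ell$ paths with $\ell$ edges start at a given vertex. Hence
\[
S_v(\eta)\leq\frac32\sum_{\ell\geq0}\big((1+\eta)(1-\eta)\big)^\ell=\frac3{2\eta^2},
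\]
and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
Let $a=\Eb[\tanh^2X]$. In the first case, regard the absence of an edge as a zero coupling. Then $a_{vw}=da/n$ for all pairs, so $\sum_wa_{vw}\leq da<1$. In the third case, $\sum_wa_{vw}\leq\beta^2<1$. The paths with $\ell$ edges from a given vertex therefore have total weight at most $(da)^\ell$ and $\beta^{2\ell}$, respectively.

In the second case, $\sum_wa_{vw}\leq2k$. Choose $d'>d_k$ with $d'a<1$. By the definition of the connective constant, the paths with $\ell$ edges from a given vertex have total weight $O((d'a)^\ell)$.

In all three cases, the spin glass is $M$-tame for a constant $M$, and $S_v(\eta)=O(1)$ for a sufficiently small constant $\eta$. Apply Theorem~\ref{thm:main} with $\delta=1/(2n)$.
\end{proof}

\section{Properties of the random couplings}\label{sec:moments}

It remains to prove Lemmas~\ref{lem:decouple}, \ref{lem:tame} and~\ref{lem:marginal}.

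\begin{proof}[Proof of Lemma~\ref{lem:decouple}]
We have $W_x(\sigma)=\exp\big(\sum_wx_w|J_{vw}|\sigma_w-\kappa\big)$. For $k\geq1$, integrating the inequality $\tanh(ky)\leq k\tanh y$ from $0$ to $|J|$ gives $\log\cosh(kJ)\leq k^2\log\cosh J$. Hence
\[
\Eb_x[W_x(\sigma)^{\pm k}]\leq\emm^{k\kappa}\prod_w\cosh(kJ_{vw})\leq\emm^{2k^2\kappa}.
\]
Jensen's inequality gives $\nu(W_x)^{\pm k}\leq\nu(W_x^{\pm k})$, which completes part 1. This argument works for any distribution $\nu$ that does not depend on $x$.

For part 2, write $\Qc=\sum_i\ell_i^2$ with linear functionals $\ell_i$. Expanding the product $W_x$ shows that the function $G_i(x)=\ell_i(W_xf)$ has Fourier coefficients $\hat G_i(A)=t_A\,\ell_i(\chi_Af)$. Bonami's hypercontractive inequality \cite[Chapter 9]{OD} states that
\[
\big(\Eb_x[G^4]\big)^{1/2}\leq\sum_A3^{|A|}\hat G(A)^2
\]
for every real function $G$ on the cube. Combine this with $\Eb_x[YG_i^2]\leq(\Eb_x[Y^2])^{1/2}(\Eb_x[G_i^4])^{1/2}$, and sum over $i$. The statements for $W'$ follow by setting $J_{vw}=0$, which does not increase $\kappa$.
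\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
Since $C|J|\leq J^2/M+C^2M/4$, tameness gives $\Eb[J_e^2\emm^{C|J_e|}]\leq M_1a_e$, where $M_1=M\emm^{C^2M/4}$. From $\log\cosh J\leq\min\{J^2,|J|\}$ and $\emm^y\leq1+y\emm^y$, we obtain
\[
(\cosh J)^C\leq1+CJ^2\emm^{C|J|},\qquad(\cosh J)^C\tanh^2J\leq J^2\emm^{C|J|}.
\]
By independence, $\Eb[\emm^{C\kappa}]\leq\prod_w(1+CM_1a_{vw})\leq\emm^{CM_1M}$, and $\Eb[\emm^{C\kappa}t_w^2]\leq\emm^{CM_1M}M_1a_{vw}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:marginal}]
Use the notation of Section~\ref{sec:cavity} with $U=V$ and $v=i$. Let $\nu'$ be $\nu$ conditioned on $\sigma_j=\tau_j$ for all $j>i$. This distribution does not depend on $x$. Since $h_i\tau_i=|h_i|$,
\[
\frac1{p_i}=1+\emm^{-2|h_i|}\,\frac{\nu'(W_{-\tau_ix})}{\nu'(W_{\tau_ix})}.
\]
By Cauchy--Schwarz and Lemma~\ref{lem:decouple}(1), applied to $\nu'$ with $k=2$, we get $\Eb_x[1/p_i]\leq1+\emm^{8\kappa}$. Lemma~\ref{lem:tame} bounds the expectation of the right side by a constant depending only on $M$.
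\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AB} E.~Abbe and E.~Boix-Adser\`a. An information-percolation bound for spin synchronization on general graphs. \emph{Ann. Appl. Probab.}, 2020.

\bibitem{ABSY} A.~Adhikari, C.~Brennecke, P.~von Soosten and H.-T.~Yau. Dynamical approach to the TAP equations for the Sherrington--Kirkpatrick model. \emph{J. Stat. Phys.}, 2021.

\bibitem{AKV} N.~Anari, F.~Koehler and T.-D.~Vuong. Trickle-down in localization schemes and applications. \emph{STOC}, 2024.

\bibitem{BHLLR} F.~Bencs, B.~Huang, D.~Z.~Lee, K.~Liu and G.~Regts. On zeros and algorithms for disordered systems II: The antiferromagnetic Ising model up to Kesten--Stigum. arXiv:2610.40598, 2026.

\bibitem{BKMP} N.~Berger, C.~Kenyon, E.~Mossel and Y.~Peres. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields}, 2005.

\bibitem{BGGS} I.~Bez\'akov\'a, A.~Galanis, L.~A.~Goldberg and D.~\v{S}tefankovi\v{c}. Fast sampling via spectral independence beyond bounded-degree graphs. \emph{ACM Trans. Algorithms}, 2024.

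\bibitem{Cel} M.~Celentano. Sudakov--Fernique post-AMP, and a new proof of the local convexity of the TAP free energy. \emph{Ann. Probab.}, 2024.

\bibitem{CMM} F.~Cesi, C.~Maes and F.~Martinelli. Relaxation of disordered magnets in the Griffiths' regime. \emph{Comm. Math. Phys.}, 1997.

\bibitem{CFJMYZ} X.~Chen, W.~Feng, Z.~Ju, T.~Miao, Y.~Yin and X.~Zhang. Faster mixing of the Jerrum--Sinclair chain. \emph{FOCS}, 2025.

\bibitem{CWZ} Zejia Chen, C.~Wang and X.~Zhang. Zero-freeness for random regular graphs up to the replica symmetry breaking threshold. arXiv:2610.40510, 2026.

\bibitem{CLV} Zongchen Chen, K.~Liu and E.~Vigoda. Rapid mixing of Glauber dynamics up to uniqueness via contraction. \emph{FOCS}, 2020.

\bibitem{Eft} C.~Efthymiou. On sampling symmetric Gibbs distributions on sparse random graphs and hypergraphs. \emph{ICALP}, 2022.

\bibitem{EZ} C.~Efthymiou and K.~Zampetakis. On sampling diluted spin-glasses with unbounded interactions. arXiv:2603.22432, 2026.

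\bibitem{EMS} A.~El Alaoui, A.~Montanari and M.~Sellke. Sampling from the Sherrington--Kirkpatrick Gibbs measure via algorithmic stochastic localization. \emph{FOCS}, 2022.

\bibitem{EKZ} R.~Eldan, F.~Koehler and O.~Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. \emph{Probab. Theory Related Fields}, 2022.

\bibitem{Enf} P.~Enflo. On the nonexistence of uniform homeomorphisms between $L_p$-spaces. \emph{Ark. Mat.}, 1969.

\bibitem{EKPS} W.~Evans, C.~Kenyon, Y.~Peres and L.~J.~Schulman. Broadcasting on trees and the Ising model. \emph{Ann. Appl. Probab.}, 2000.

\bibitem{FZ} J.~Fr\"ohlich and B.~Zegarlinski. The high-temperature phase of long-range spin glasses. \emph{Comm. Math. Phys.}, 1987.

\bibitem{GSV} A.~Galanis, D.~\v{S}tefankovi\v{c} and E.~Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. \emph{Combin. Probab. Comput.}, 2016.

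\bibitem{GZ} A.~Galanis and X.~Zhang. Sampling colourings of $G(n,d/n)$ down to non-reconstruction. arXiv:2611.40185, 2026.

\bibitem{HMRW} B.~Huang, S.~Mohanty, A.~Rajaraman and D.~X.~Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. \emph{STOC}, 2025.

\bibitem{LMS} M.~Liero, A.~Mielke and G.~Savar\'e. Optimal entropy-transport problems and a new Hellinger--Kantorovich distance between positive measures. \emph{Invent. Math.}, 2018.

\bibitem{LMRW} K.~Liu, S.~Mohanty, A.~Rajaraman and D.~X.~Wu. Fast mixing in sparse random Ising models. \emph{FOCS}, 2024.

\bibitem{New} C.~M.~Newman. \emph{Topics in Disordered Systems}. Birkh\"auser, 1997.

\bibitem{OD} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PW} Y.~Polyanskiy and Y.~Wu. Application of the information-percolation method to reconstruction problems on graphs. \emph{Math. Stat. Learn.}, 2020.

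\bibitem{PT} A.~P\"onitz and P.~Tittmann. Improved upper bounds for self-avoiding walks in $\Zb^d$. \emph{Electron. J. Combin.}, 2000.

\bibitem{SKcrit} \emph{Sampling from the Sherrington--Kirkpatrick model up to criticality}. Preprint, 2026. As cited in A.~Galanis and D.~\v{S}tefankovi\v{c}, Low-temperature sampling via equilibrium disagreements, arXiv:2611.08416.

\bibitem{SSSY} A.~Sinclair, P.~Srivastava, D.~\v{S}tefankovi\v{c} and Y.~Yin. Spatial mixing and the connective constant: optimal bounds. \emph{Probab. Theory Related Fields}, 2017.

\bibitem{SS} A.~Sly and N.~Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.}, 2014.

\bibitem{Wei} D.~Weitz. Counting independent sets up to the tree threshold. \emph{STOC}, 2006.

\bibitem{YZ} Y.~Yin and X.~Zhang. Deterministic approximate counting beyond bounded degree. arXiv:2611.41741, 2026.

\end{thebibliography}

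\end{document}
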